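# Margulis asymptotics for geodesic arcs on arbitrary smooth surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a closed $C^\infty$ Riemannian surface whose geodesic flow has topological entropy $h>0$. Let $n_T(p,q)$ be the number of geodesic arcs of length at most $T$ from $p$ to $q$. We prove that, for every $p$ and almost every $q$,
$$\lim_{T\to\infty}e^{-hT}n_T(p,q)=c(p,q),$$
where $c$ is Hölder continuous and not identically zero. Nothing is assumed about curvature or conjugate points. In particular, Mañé's entropy formula sharpens to $\iint n_T\sim Ce^{hT}$.

## 1. Introduction

For points $p,q$ of a closed Riemannian manifold $M$, let $n_T(p,q)$ count the geodesic arcs from $p$ to $q$ with length in $(0,T]$. Its growth is governed by the topological entropy $h$ of the geodesic flow. Finding its exact asymptotics is the two-point counterpart of the prime geodesic theorem.

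Huber [Hu] solved this problem for hyperbolic surfaces, and Margulis [Mar] proved $n_T(p,q)\sim c(p,q)e^{hT}$ in variable negative curvature. For negatively curved surfaces, Pollicott and Sharp [PS] obtained exponential error terms for growth functions, and Dang and Rivière [DR] continued the Poincaré series meromorphically. Knieper [Kn] and Link [Lin] treated rank one spaces, and Wu [Wu] obtained volume asymptotics for higher genus surfaces without conjugate points. In all these settings each homotopy class contains exactly one geodesic arc.

For a general metric there may be many arcs in each homotopy class, and hyperbolic and elliptic behaviour may coexist. The basic result is Mañé's formula [Mañ], valid for every $C^\infty$ metric:
$$\lim_{T\to\infty}\frac1T\log\iint n_T(p,q)\,dp\,dq=h. \tag{1.1}$$
Mañé asked whether it holds at almost every $(p,q)$ without integration. Burns and Paternain [BP] found metrics on $S^2$ for which it fails on a set of positive measure. To our knowledge, no asymptotic formula beyond the logarithmic scale was known for general metrics, even on surfaces and even for the integral in (1.1).

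Much more is known about recurrent orbits. Three-dimensional flows have symbolic codings [LS, BCL], and smooth ones with positive entropy have finitely many ergodic measures of maximal entropy [Z1, BLY, BCLLY]. For smooth surface diffeomorphisms, Liao and Tong [LT1, LT2] obtained exact asymptotics for saddle periodic points. These results do not count orbit segments with prescribed ends, and the volume growth formulas we know in this generality remain logarithmic [Y, Z2].

We extend Margulis' theorem to all smooth surfaces of positive entropy. This includes every metric on a surface of negative Euler characteristic.

**Theorem 1.1.** *Let $M$ be a closed $C^\infty$ Riemannian surface with $h>0$. There are $\delta>0$ and a symmetric Hölder continuous function $c:M\times M\to[0,\infty)$, not identically zero, such that for every $p$ and almost every $q$:*

1. *$e^{-hT}n_T(p,q)\to c(p,q)$ as $T\to\infty$;*
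2. *the series $P(z;p,q)=\sum_\gamma e^{-z\,\mathrm{length}(\gamma)}$, taken over the geodesic arcs from $p$ to $q$, extends meromorphically to $\Re z>h-\delta$. Its only possible pole in $\Re z\ge h$ is a simple pole at $h$.*

*For every $p$, the convergence in (1) also holds in $L^1(dq)$.*

**Corollary 1.2.** *There is $C>0$ with $\iint n_T(p,q)\,dp\,dq\sim Ce^{hT}$. Moreover, $\frac1T\log n_T(p,q)\to h$ for almost every pair in a nonempty open subset of $M\times M$.*

The same method gives the growth of wave fronts and, more generally, of Legendrian curves.

**Theorem 1.3.** *Let $\phi_t$ be the Reeb flow of a $C^\infty$ contact form $\eta$ on a closed three-manifold $Y$, with topological entropy $h>0$. Assume that $\ker\eta$ contains a smooth line field. For every compact $C^\infty$ Legendrian curve $\Gamma$ and every Riemannian metric on $Y$, the finite limit*
$$\lim_{t\to\infty}e^{-ht}\,\mathrm{length}(\phi_t\Gamma)$$
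*exists. It vanishes only if the exponential growth rate of the length is less than $h$.*

**Remark 1.4.** The null set in Theorem 1.1 is needed, since $n_T(p,q)$ can be infinite when $M$ contains a round hemisphere. By [BP], $c$ can vanish on a set of positive measure. We do not obtain a rate of convergence.

**Strategy of proof**

Following Liao and Tong [LT1], we set a local packing bound against an exponential gap. They show that orbits avoiding a fixed "magic" cylinder have a strict exponential deficit, which absorbs the subexponential loss in Burguet's local packing bound [Bu]. The remaining orbits satisfy a renewal equation, and mixing determines the poles on the critical line. A geodesic arc need not be visible in any coding, so we work on a compact space of Legendrian arcs.

1. **Packing and an exponential gap.** Yomdin theory cuts the image of an arc into roughly $e^{ht}$ nearly straight pieces. The flow preserves the area between two nearby arcs, and this area is shared among the pieces. Concavity then gives a strict gap.
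2. **The renewal equation.** The gap yields a meromorphic generating function. The use of norms defined by testing on curves comes from Gouëzel–Liverani [GL] and Baladi–Demers [BD], and the averaging in time from Liverani [Liv].
3. **The pole at $h$ is simple.** A multiple pole would produce a one-way connection between two horseshoes. We exclude this by Poincaré recurrence and the quadrilateral argument of Buzzi, Crovisier and Sarig [BCS1]. To adapt that argument to flows, we bound transit times between small sections. Related area arguments for Reeb flows appear in [CM].
4. **There is no other pole on the line.** Such a pole would give an eigenfunction for a measure of maximal entropy, contradicting [LLS].

**Organization of the paper**

Section 2 gives the background and states two main propositions. Section 3 proves the packing and matching estimates. Sections 4 and 5 prove the two propositions, and Section 6 deduces the counting results.

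## 2. Preliminaries

### 2.1. Standard arcs

Until Section 6 we work in the setting of Theorem 1.3. Let $X$ be the Reeb field and $\xi=\ker\eta$. Fix a metric for which $X$ is a unit normal to $\xi$ and $d\eta$ is the area form of $\xi$. Embed $Y$ isometrically in a Euclidean space, and measure distances there. Choose $L>0$ with $|\phi_tx-\phi_ty|\le Ce^{L|t|}|x-y|$, and put
$$a=\min\{1/3,\ h/(8L)\},\qquad \delta=ah/4 .$$
We write $B_t(y,\rho)$ for the Bowen ball over the time interval $[0,t]$. Constants $C$ are independent of $t$, while those in $O_t(\cdot)$ may depend on it. *Smooth* means $C^\infty$.

**Definition 2.1.** Let $r\ge2$ be an integer. An *arc* is a point or a compact embedded Legendrian arc of class $C^{r,1}$. Its length is denoted by $|\sigma|$. It is *standard* if it is a point, or if $|\sigma|\le1$ and its arclength parametrization $\gamma$ satisfies
$$|\gamma^{(j+1)}|\le\tfrac1{10}|\sigma|^{-j},\qquad 1\le j\le r .$$

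The value of $r$ is fixed after Lemma 3.1. Subarcs of standard arcs are standard, and every arc has a finite subdivision into standard arcs. The set $\mathcal K$ of standard arcs is compact for the Hausdorff distance $d_H$, and length is continuous on it.

Every arc can be subdivided into limits of smooth standard arcs. Indeed, in a Darboux chart one mollifies two coordinates and recovers the third from the Legendrian condition. We call this property *density of smooth arcs*.

### 2.2. Yomdin theory

**Theorem 2.2** (Yomdin [Y]). *Let $\psi_t$ be a smooth flow on a closed submanifold $W$ of a Euclidean space, and let $\epsilon>0$. For every large $r$ there are $\rho,C>0$ with the following property. Suppose that the derivatives of orders $1,\dots,r$ of $c:[0,1]\to W$ are bounded by $2$. Then each set $c^{-1}(B_t(y,\rho))$ is covered by at most $Ce^{\epsilon t}$ intervals such that, after affine rescaling of any of them to $[0,1]$, the derivatives of orders $1,\dots,r$ of $\psi_s\circ c$ are bounded by $1$ for $-1\le s\le t+1$.*

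Affine reparametrizations suffice for curves, by the Landau–Kolmogorov inequality; see [BCS2, §4]. The proof needs only an almost everywhere bound on the last derivative.

### 2.3. Pesin theory and horseshoes

We write $W^u(x),W^s(x)$ for strong unstable and stable manifolds, and $W^{cu},W^{cs}$ for their saturations by the flow. An arc $\tau$ is *contracting* if $\operatorname{diam}\phi_{-t}\tau\to0$ exponentially as $t\to\infty$. A *horseshoe orbit* is a hyperbolic closed orbit with a transverse homoclinic orbit.

**Theorem 2.3.** *Let $\mu$ be an ergodic invariant measure of positive entropy.*

1. *(Pesin; see [BaP].) For almost every $x$, $W^u(x)$ is a smooth injectively immersed Legendrian curve. Every contracting arc through $x$ is a subarc of it, and the lengths of its compact subarcs tend to zero in backward time.*
2. *(Inclination lemma.) The following holds for almost every $x$, and for every $x$ on a hyperbolic closed orbit. If a smooth curve $\sigma$ meets $W^{cs}(x)$ transversally at an interior point, then every compact subarc of $W^u(x)$ is a $C^{r+1}$ limit of subarcs of curves $\phi_t\sigma$, with $t\to\infty$.*
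3. *(Katok [Ka]; see [LY, BCL] for flows.) There is a horseshoe orbit $O$ such that, for almost every $x$, $W^u(x)$ meets $W^{cs}(O)$ transversally and $W^{cu}(O)$ meets $W^{cs}(x)$ transversally.*
4. *(Ledrappier–Lima–Sarig [LLS].) If $\mu$ has entropy $h$, then the Reeb flow is Bernoulli with respect to $\mu$.*

Assertion (2) is usually stated with $C^1$ convergence [BCS1, BCL], and the same proof gives the version above. After the Pesin charts are shrunk by a tempered factor, the maps between them are $C^{r+2}$-close to linear. The graph transform over the unstable axis therefore keeps $C^{r+2}$ norms bounded.

Every point is the centre of a chart, of uniform size and with uniformly bounded derivatives, in which $\eta=dx_3+\frac12(x_1dx_2-x_2dx_1)$. A *section* is the disc $\{x_3=0,\ x_1^2+x_2^2<\rho_0^2\}$ in such a chart. The radius $\rho_0$ is fixed in Lemma 5.3.

**Lemma 2.4.** *Let $O$ be a horseshoe orbit. Some section contains closed quadrilaterals $Q'\subset\operatorname{int}Q$, each with two "stable" sides in $W^{cs}(O)$ and two "unstable" sides in $W^{cu}(O)$, such that:*

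- *$\operatorname{int}Q'$ meets both $W^{cs}(O)$ and $W^{cu}(O)$;*
- *every smooth curve in $Q$ joining $Q'$ to a stable (respectively unstable) side of $Q$ meets $W^{cs}(O)$ (respectively $W^{cu}(O)$) transversally.*

*One can choose $Q$ disjoint from any two given closed orbits.*

*Proof.* Take a horseshoe containing $O$. Centre the section at a nonperiodic point which is accumulated by the horseshoe on both sides of its stable and unstable curves. Leaves of $W^{cs}(O)$ and $W^{cu}(O)$ are dense in the two local laminations. Choose the sides among these leaves, so that a nonempty open set of leaves separates $Q'$ from each side of $Q$.

Such a set of leaves has positive transverse dimension. The laminations have smooth leaves and Lipschitz holonomies. By the dynamical Sard theorem [BCS1, §4], the leaves tangent to a given smooth curve have transverse dimension zero. Hence some intersection is transverse, and it persists for nearby leaves. ∎

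### 2.4. Additive functionals

For $\sigma,\sigma'\in\mathcal K$, put
$$\varrho(\sigma,\sigma')=d_H(\sigma,\sigma')\max\{|\sigma|,|\sigma'|\}.$$
This plays the role of the area between the two arcs. Let $\mathcal B$ consist of the functions $\Phi:\mathcal K\to\mathbb C$ that vanish on points, are additive under subdivision, and satisfy
$$|\Phi(\sigma)-\Phi(\sigma')|\le\|\Phi\|\,\varrho(\sigma,\sigma')^a$$
for some least constant $\|\Phi\|<\infty$. This is a Banach space, with $\|\Phi\|_\infty\le\|\Phi\|$. By Arzelà–Ascoli, its unit ball is compact for $\|\cdot\|_\infty$.

Each $\Phi$ extends additively to all arcs and to closed Legendrian curves. Define, arc by arc,
$$\mathcal T_t\Phi(\sigma)=\Phi(\phi_t\sigma),\qquad \mathcal R(z)=\int_0^\infty e^{-zt}\,\mathcal T_t\,dt .$$
Our theorems rest on the next two propositions, proved in Sections 4 and 5.

**Proposition 2.5.** *The operator $\mathcal R(z)$ is bounded on $\mathcal B$ for $\Re z>2h$. It extends meromorphically to $\Re z>h-\delta$, with polar parts of finite rank.*

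**Proposition 2.6.** *Let $\Phi\in\mathcal B$ satisfy $|\Phi(\sigma)|\le C|\sigma|$. The only possible pole of $\mathcal R(z)\Phi$ in $\Re z\ge h$ is a simple pole at $h$.*

## 3. Packing and matching of arcs

### 3.1. The local packing bound

Let $\lambda_t$ be the factor by which $\phi_t$ stretches the tangent vectors of an arc. Call an arc $\sigma$ *$t$-regular* if $\phi_s\sigma$ is standard for $|s-t|\le1$ and $\lambda_t$ varies on $\sigma$ by a factor at most $2$. This property passes to subarcs.

**Lemma 3.1.** *Let $\epsilon>0$. For every large $r$ there are $\rho,C>0$ such that, for all standard $\sigma$, all $y\in Y$ and all $t\ge0$:*

1. *$\sigma\cap B_t(y,\rho)$ is covered by at most $Ce^{\epsilon t}$ $t$-regular subarcs;*
2. *$\sigma$ has a subdivision into at most $Ce^{(h+\epsilon)t}$ $t$-regular subarcs.*

*Proof.* As in [BCS2], we lift the flow to the space of directions. Let $\hat\phi_t$ be the induced flow on the unit circle bundle of $\xi$. Let $\hat\rho$ be the radius given by Theorem 2.2 for $\hat\phi$ and $\epsilon/4$.

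The maps between fibres are homeomorphisms of circles. So each fibre is covered by $O(m)$ Bowen balls of $\hat\phi$ of length $m$ and radius $\hat\rho/4$. Fix $m$ for which this number is at most $e^{\epsilon m/4}$. For small $\rho$, the doubled balls cover all fibres over the $\rho$-neighbourhood of the base point. By concatenation, the preimage of $B_t(y,\rho)$ is covered by $Ce^{\epsilon t/4}$ Bowen balls of length $t$ and radius $\hat\rho$.

Parametrize $\sigma$ on $[0,1]$ with constant speed, and apply Theorem 2.2 to its tangent lift $\hat c$. There is a smooth function $f$ on the circle bundle with
$$\log\lambda_s=\int_0^sf(\hat\phi_{s'}\hat c)\,ds' .$$
On each rescaled interval, the derivatives of $\log\lambda_s$ of orders $1,\dots,r$ are theref ore $O(1+t)$. Cut each interval into $C(1+t)$ equal parts and rescale again. We can then make the speed of the image as small as we wish, together with the first $r$ derivatives of its logarithm and of the unit tangent. Passing to arclength shows that the parts are $t$-regular. This proves (1).

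For (2), apply (1) with $\epsilon/2$ and cover $Y$ by $Ce^{(h+\epsilon/2)t}$ Bowen balls. ∎

From now on $r$ is fixed so that the lemma holds with $\epsilon=\delta$. For a *smooth* arc, both conclusions hold for every $\epsilon>0$, with constants depending on the arc. To see this, apply the lemma with a larger $r$.

### 3.2. Matching nearby arcs

For two standard arcs $\sigma,\sigma'$, write $d=d_H(\sigma,\sigma')$, $\ell=\max\{|\sigma|,|\sigma'|\}$ and $\varrho=d\ell$.

**Lemma 3.2.** *The arcs have parametrizations $c,c'$ on $[0,1]$ whose first two derivatives are at most $C\ell$, and*
$$|c-c'|\le Cd,\qquad|\dot c-\dot c'|\le C\sqrt{d\ell}.$$
*If $d\le\ell/100$, both speeds are at least $\ell/2$.*

*Proof.* If $d>\ell/100$, use constant speed. Otherwise, both arcs are graphs of slope at most $1/4$ over intervals of the line spanned by the chord of the longer arc. The endpoints of these intervals differ by at most $d$. Parametrize both arcs affinely by the abscissa. The bound on $\dot c-\dot c'$ follows by interpolation. ∎

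In particular, the length functional $\mathrm{Len}$ belongs to $\mathcal B$, as does the length for any other Riemannian metric.

A *matching at time $t$* is a finite list of triples $(\tau_i,\tau_i',\beta_i)$ with the following properties. The arcs $\tau_i,\tau_i'\subset\phi_t(\sigma\cup\sigma')$ and $\phi_{\beta_i}\tau_i$ are standard. Apart from additional one-point arcs, the $\tau_i$ subdivide $\phi_t\sigma$ and the $\tau_i'$ subdivide $\phi_t\sigma'$. The *cost* of the matching is
$$\sum_i\varrho(\phi_{\beta_i}\tau_i,\tau_i')^a .$$

**Proposition 3.3.** *Let $t\ge0$.*

1. *There is always a matching with all $\beta_i=0$ and cost at most $Ce^{2ht}\varrho^a$.*
2. *There is $\varrho_t>0$ such that, if $\varrho\le\varrho_t$, there is a matching with $O_t(1)$ triples, $|\beta_i|\le C\varrho^{1/2}$, and cost at most $Ce^{(h-2\delta)t}\varrho^a$.*

*Proof.* Subdivide $[0,1]$ so that every part is $t$-regular for both $c$ and $c'$, and match the corresponding images. Each pair contributes at most $C(e^{2Lt}\varrho)^a$. Since $h+\delta+2La<2h$, this proves (1).

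If $\ell\le e^{-Lt}$, both arcs are covered by boundedly many Bowen balls. Then $Ce^{\delta t}$ parts suffice. Since $\delta+2La\le h-2\delta$, this proves (2) for such arcs.

Now let $\ell>e^{-Lt}$. By choosing $\varrho_t$ small we may take $d$ as small as we wish in terms of $t$.

**Step 1: removing the tangential displacement.** Put $v=\dot c$ and $w=c'-c$. Decompose orthogonally at $c(u)$:
$$w=\beta X+w^\xi+O(d^2),\qquad w^\xi\in\xi .$$
Let $A=D_{c(u)}\phi_t$, and set
$$\kappa=-\frac{\langle Aw^\xi,Av\rangle}{|Av|^2},\qquad\pi(u)=u+\kappa(u).$$
By Lemma 3.2, $\kappa=O_t(d)$ and $\dot\kappa=O_t(\sqrt d)$. So $\pi$ is a diffeomorphism between intervals $I,\pi(I)\subset[0,1]$, whose complements have length $O_t(d)$.

The vector $A(w^\xi+\kappa v)\in\xi$ is orthogonal to $Av$. Since $A$ preserves $d\eta$, its norm is
$$\frac{|d\eta(v,w^\xi)|}{|Av|}\le \frac{Cd}{\lambda_t(u)} .$$
Taylor's formula now gives
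$$\big|\phi_tc'(\pi u)-\phi_{t+\beta(u)}c(u)\big|\le \frac{Cd}{\lambda_t(u)}+O_t(d^{3/2}).\tag{3.1}$$
The speeds of $\phi_tc'\circ\pi$ and $\phi_tc$ agree up to a factor $1+O_t(\sqrt d)$.

**Step 2: the time shift.** Extend $\eta$ to the ambient space, so that it equals $\langle X,\cdot\rangle$ at points of $Y$. Apply Stokes' formula to the strip $(u,s)\mapsto c(u)+sw(u)$. Its sides $s=0$ and $s=1$ are Legendrian, so
$$|\beta(u)-\beta(u')|\le Cd\,\ell\,|u-u'|+Cd^2.\tag{3.2}$$

**Step 3: sharing the area.** Subdivide $I$ into $n\le Ce^{(h+\delta)t}$ intervals $I_i$ that are $t$-regular for both $c$ and $c'\circ\pi$. Let $\tau_i,\tau_i'$ be their images at time $t$. Let $\beta_i,\lambda_i$ be the values of $\beta,\lambda_t$ at a point of $I_i$. Then $|\beta_i|\le Cd\le C\varrho^{1/2}$.

The lengths of $\tau_i$, $\tau_i'$ and $\phi_{\beta_i}\tau_i$ are comparable to $\lambda_i\ell|I_i|$. In particular, $\ell|I_i|\le C/\lambda_i$. For small $d$, estimates (3.1) and (3.2) give $d_H(\phi_{\beta_i}\tau_i,\tau_i')\le Cd/\lambda_i$. Hence
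$$\varrho(\phi_{\beta_i}\tau_i,\tau_i')\le C\varrho\,|I_i| .$$
By concavity, these triples cost at most $Cn^{1-a}\varrho^a\le Ce^{(h-3\delta)t}\varrho^a$.

The omitted ends give $O_t(1)$ standard arcs of length $O_t(d)$. Match each with one of its own points, with zero time shift. This costs $O_t(d^{2a})$, which is at most $\varrho^a$ for small $d$. ∎

## 4. The renewal equation

*Proof of Proposition 2.5.* Proposition 3.3(1) gives $\|\mathcal T_t\|\le Ce^{2ht}$, which proves the first assertion.

Fix a smooth probability density $\chi$ supported in $(0,1)$. For a large $m$, chosen below, define the entire operator functions
$$\mathcal Q(z)=\int\chi(t-m)e^{-zt}\mathcal T_t\,dt,\qquad
\mathcal E(z)=\int_0^{m+1}\Big(1-\int_0^t\chi(s-m)\,ds\Big)e^{-zt}\mathcal T_t\,dt .$$
For $\Re z>2h$, the semigroup law gives the renewal equation
$$\mathcal R(z)=\mathcal E(z)+\mathcal Q(z)\mathcal R(z).\tag{4.1}$$

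Let $\Re z>h-\delta$. Write $\mathcal Q(z)\Phi=e^{-zm}\mathcal T_m\Psi$, where $\Psi=\int\chi(s)e^{-zs}\mathcal T_s\Phi\,ds$. Then $\|\Psi\|\le C\|\Phi\|$, with $C$ independent of $z$ and $m$. Moving a time shift onto the weight $\chi(s)e^{-zs}$ gives
$$|\Psi(\phi_\beta\tau)-\Psi(\tau)|\le C_z|\beta|\,\|\Phi\|_\infty\qquad(\tau\in\mathcal K,\ |\beta|\le1).$$
If $\varrho(\sigma,\sigma')\le\varrho_m$, Proposition 3.3(2) therefore yields
$$|\mathcal T_m\Psi(\sigma)-\mathcal T_m\Psi(\sigma')|\le Ce^{(h-2\delta)m}\|\Phi\|\varrho^a+C_{m,z}\|\Phi\|_\infty\varrho^{1/2}.$$
If $\varrho>\varrho_m$, the left side is at most $C_m\|\Phi\|_\infty\varrho^a$. So for large $m$, independent of $z$,
$$\|\mathcal Q(z)\Phi\|\le\tfrac12\|\Phi\|+C_{m,z}\|\Phi\|_\infty .$$

The operator $\mathcal Q(z)$ is also bounded for $\|\cdot\|_\infty$. By Hennion's theorem [He], its essential spectral radius is at most $1/2$. Thus $I-\mathcal Q(z)$ is Fredholm on the half-plane, and it is invertible for large $\Re z$. The analytic Fredholm theorem and (4.1) complete the proof. ∎

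## 5. Poles on the critical line

For a smooth arc, the integral defining $\mathcal R(z)\Phi(\sigma)$ converges for $\Re z>h$, by the remark after Lemma 3.1. By density of smooth arcs, $\mathcal R$ has no pole in this half-plane. Moreover, if $|\Phi|\le C\,\mathrm{Len}$, then
$$|\mathcal R(z)\Phi|\le C\,\mathcal R(\Re z)\mathrm{Len}\qquad(\Re z>h).\tag{5.1}$$
We shall also use that, for each $t$,
$$\mathcal T_t\mathcal R(z)-e^{zt}\mathcal R(z)\ \text{ is entire.}\tag{5.2}$$

### 5.1. Arcs avoiding a compact set

A closed set $\mathcal C\subset\mathcal K$ is an *invariant class* if it contains every standard subarc, points included, of $\phi_t\sigma$ for $\sigma\in\mathcal C$ and $t\in\mathbb R$. A curve *belongs to* $\mathcal C$ if all its standard subarcs do.

In this subsection we fix an invariant class $\mathcal C$ and $\Phi\in\mathcal B$ such that
$$\Phi\ge0\quad\text{and}\quad\mathcal T_t\Phi=e^{ht}\Phi\quad\text{on }\mathcal C .$$
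We also fix $\sigma_0\in\mathcal C$ with $\Phi(\sigma_0)>0$. On each arc $\tau$ belonging to $\mathcal C$, the functional $\Phi$ defines a nonatomic measure $m_\tau$. These measures satisfy $m_{\phi_t\tau}=e^{ht}(\phi_t)_*m_\tau$, and they depend weak$^*$ continuously on $\tau\in\mathcal C$.

The set $Z=\{\sigma\in\mathcal C:\Phi(\sigma)=0\}$ is an invariant class. Put
$$D(\sigma)=\min_{\sigma'\in Z}\varrho(\sigma,\sigma').$$
Then $D$ is continuous, and $\Phi\le\|\Phi\|D^a$ on $\mathcal C$. Choose $m$ so large that the cost in Proposition 3.3(2) at time $m$ is at most $\frac12e^{hm}\varrho^a$. Let
$$g=\phi_m,\qquad G=\{\sigma\in\mathcal C:D(\sigma)\ge\varrho_m\}.$$
The set $G$ is compact, so $\Phi$ has a positive lower bound on it. It plays the part of the magic cylinder of [LT1].

For $\sigma\in\mathcal C\setminus Z$, we subdivide $g\sigma$ into at most $N$ standard *children* $\tau$, where $N\ge2$ is a constant. If $\sigma\in G$, we use Lemma 3.1. Otherwise we match a nearest element of $Z$ with $\sigma$, and obtain
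$$\sum_\tau D(\tau)^a\le\tfrac12e^{hm}D(\sigma)^a .\tag{5.3}$$

Let $\nu=m_{\sigma_0}/\Phi(\sigma_0)$. For $\nu$-almost every $x$, let $\sigma_j(x)$ be the descendant of $\sigma_0$ of generation $j$ containing $g^jx$. This is a Markov chain, which moves from $\sigma$ to a child $\tau$ with probability $e^{-hm}\Phi(\tau)/\Phi(\sigma)$. Put $V=D^a/\Phi$, so that $V\ge1/\|\Phi\|$.

**Lemma 5.1.** *There are $C,\theta>0$ such that, for $0\le i\le j$ and $s>0$,*
$$\int V(\sigma_j)\,d\nu\le C,\qquad \nu\{\Phi(\sigma_j)\le s\}\le Cs^\theta,\qquad
\nu\{\operatorname{diam}g^{-i}\sigma_j>e^{-hmi/2}\}\le Ce^{-\theta i}.$$

*Proof.* Given $\sigma_j$, the expectation of $V(\sigma_{j+1})$ is at most $V(\sigma_j)/2$ outside $G$, by (5.3). On $G$ it is bounded. This proves the first estimate. It also shows that the chain avoids $G$ at $i$ prescribed consecutive times with probability at most $C2^{-i}$.

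Starting from $G$ or from $\sigma_0$, the probability of having $\Phi\le s$ after $k$ steps is at most $CN^ks$. Hence
$$\nu\{\Phi(\sigma_j)\le s\}\le C2^{-i}+CiN^is\qquad\text{for every } i\ge1 .$$
Taking $N^i$ comparable to $s^{-1/2}$ gives the second estimate.

Finally, condition on $\sigma_{j-i}$. The possible arcs $g^{-i}\sigma_j$ lie in it and have disjoint interiors. So at most $e^{hmi/2}$ of them are longer than $e^{-hmi/2}$. Each has conditional probability at most $Ce^{-hmi}/\Phi(\sigma_{j-i})$. The second estimate with $s=e^{-hmi/4}$ gives the third. ∎

Let $\Pi$ be a weak$^*$ limit point of the Cesàro averages of the laws of $\sigma_j$ on $\mathcal C$. The conditions $\Phi(\tau)<s$ and $\operatorname{diam}g^{-i}\tau>e^{-hmi/2}$ are open. By Lemma 5.1 and Borel–Cantelli, $\Pi$-almost every $\tau$ is therefore contracting and has $\Phi(\tau)>0$. Define
$$\mu_0=\int\frac{m_\tau}{\Phi(\tau)}\,d\Pi(\tau),\qquad\mu=\frac1m\int_0^m(\phi_t)_*\mu_0\,dt .\tag{5.4}$$

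**Lemma 5.2.** *The measure $\mu$ is flow invariant and has entropy at least $h-\delta$. If $\sigma_0$ is smooth, its entropy is $h$. Almost every $x$ is interior to a contracting arc $\tau$ belonging to $\mathcal C$, with $x\in\operatorname{supp}m_\tau$.*

*Proof.* The measure $g^j_*\nu$ is the expectation of $m_{\sigma_j}/\Phi(\sigma_j)$. So $\mu_0$ is a limit point of $\frac1n\sum_{j<n}g^j_*\nu$, and it is $g$-invariant.

A $t$-regular subarc of $\sigma_0$ has $\nu$-measure at most $Ce^{-ht}$. By Lemma 3.1(1),
$$\nu(B_t(y,\rho))\le Ce^{-(h-\epsilon)t}.$$
Here $\epsilon=\delta$ in general, and $\epsilon$ is arbitrarily small if $\sigma_0$ is smooth. Misiurewicz's argument for the variational principle [Wa, §8.2] gives $h_{\mu_0}(g)\ge(h-\epsilon)m$. The last assertion follows from (5.4). ∎

### 5.2. Connections between horseshoes

The next lemma is the only place where we use the line field in $\xi$.

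**Lemma 5.3.** *For small $\rho_0$ the following holds. Let $\Sigma,\Sigma'$ be sections. Let $c:[0,u_0]\to\Sigma$ be a smooth regular curve whose tangent direction, in the coordinates of $\Sigma$, varies by less than one radian. Suppose that $t(u)$ is smooth, $t(0)\ge1$, and $\gamma(u)=\phi_{t(u)}c(u)\in\Sigma'$ for all $u$. Then $|t(u)-t(0)|\le t(0)/2$.*

*Proof.* The curve $\gamma$ is immersed, and invariance of $\eta$ gives
$$dt=\gamma^*\eta-c^*\eta .\tag{5.5}$$
The integral of $\eta$ over any part of $c$ is $O(\rho_0^2)$.

*The curve $\gamma$ is embedded.* Otherwise it contains a simple loop $\gamma|_{[u',u]}$, which encloses area at most $\pi\rho_0^2$. Then $t(u)-t(u')=O(\rho_0^2)$, by (5.5). This is less than the least return time of $\Sigma$ to itself. Since $\gamma(u)=\gamma(u')$, we get $c(u)=c(u')$, which is impossible.

*The tangent of $\gamma$ turns slowly.* Let $\vartheta$ be a continuous argument of $\dot\gamma$ in the coordinates of $\Sigma'$. Project $\partial_u\phi_sc(u)$ to $\xi$ along $X$, and let $\omega(u,s)$ be a continuous determination of its angle with the line field. Then $|\partial_s\omega|\le C$. The oscillations of $\omega(u,0)$ and of $\omega(u,t(u))-\vartheta(u)$ are bounded. Hence
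$$\operatorname{osc}\vartheta\le C(1+\max|t|).$$

*The curve $\gamma$ winds slowly.* Identify $\Sigma'$ with a disc in $\mathbb C$. For $y\in\Sigma'\setminus\gamma$, consider the embedded curve $\log(\gamma-y)$. Its imaginary part is $\varphi=\arg(\gamma-y)$, and its tangent has argument $\vartheta-\varphi$.

Take its subarc between a minimum and a maximum of $\varphi$. The secants starting at the first endpoint, and those ending at the last, all point into one closed half-plane. By Hopf's secant homotopy, the tangent turns by at most $\pi$ between the endpoints. Thus $\operatorname{osc}\varphi\le\operatorname{osc}\vartheta+\pi$.

On the disc $\Sigma'$ one has the identity
$$\tfrac12(x_1dx_2-x_2dx_1)=\frac1{2\pi}\int_{\Sigma'}d_x\arg(x-y)\,d\mathrm{area}(y).$$
With (5.5), it gives $|t(u)-t(0)|\le C\rho_0^2(1+\max|t|)$. It suffices to take $C\rho_0^2\le1/8$. ∎

In particular, the transit time cannot blow up along $c$. By the implicit function theorem, it can be continued until either $c$ ends or $\gamma$ reaches the boundary of a given quadrilateral. The same statements hold for the reversed flow.

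**Proposition 5.4.** *Let $O_1,O_2$ be horseshoe orbits with $W^{cu}(O_2)\subset\overline{W^{cu}(O_1)}$. Then $W^{cu}(O_2)$ meets $W^{cs}(O_1)$ transversally.*

*Proof.* We may assume $O_1\ne O_2$. Choose quadrilaterals $Q_i'\subset Q_i$ as in Lemma 2.4, disjoint from $O_1\cup O_2$.

**Step 1: it suffices that $W^{cu}(O_2)$ meets $Q_1'$, or that $W^{cs}(O_1)$ meets $Q_2'$.** In the first case, write an intersection point as $\phi_tx$ with $t\ge1$. We can take $x$ on a short piece of the unstable curve of $O_2$, in a section centred on $O_2$. Move $x$ along this curve towards $O_2$, and continue the transit time by Lemma 5.3.

Since $O_2$ misses $Q_1$, the image must reach $\partial Q_1$. It lies in $W^{cu}(O_2)$, which is disjoint from $W^{cu}(O_1)$. So it reaches a stable side, and Lemma 2.4 gives a transverse intersection. The second case follows by reversing time.

**Step 2: there are arbitrarily long orbit segments from $\operatorname{int}Q_2'$ to $\operatorname{int}Q_1'$.** By hypothesis, $W^{cu}(O_1)$ meets $\operatorname{int}Q_2'$. Apply the inclination lemma to a curve in $\operatorname{int}Q_1'$ transverse to $W^{cs}(O_1)$. It shows that a nonempty open subset of $Q_1'$ flows into $\operatorname{int}Q_2'$. The flow preserves volume. By Poincaré recurrence, some of these orbits return to $\operatorname{int}Q_1'$ arbitrarily late.

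**Step 3: moving to the boundary.** Take such a segment, of large length $t$. Move its initial point along a straight ray, continuing the transit time, until one of the two endpoints reaches the boundary of its quadrilateral. We obtain $x\in Q_2'$ and $t'\ge t/2$ with $\phi_{t'}x\in Q_1'$, and one of these two points lies on a side.

If $x$ were on a stable side of $Q_2'$, then $\phi_{t'}x$ would be close to $O_2$, hence outside $Q_1'$. Likewise, $\phi_{t'}x$ is not on an unstable side of $Q_1'$. So $x\in W^{cu}(O_2)$ or $\phi_{t'}x\in W^{cs}(O_1)$, and Step 1 applies. ∎

### 5.3. The pole at $h$

**Lemma 5.5.** *The pole of $\mathcal R(z)\mathrm{Len}$ at $h$ has order at most one.*

*Proof.* The inclination lemma has the following consequence, for $x$ as in Theorem 2.3(2).

(★) If a smooth Legendrian curve belongs to an invariant class and meets $W^{cs}(x)$ transversally, then $W^u(x)$ belongs to that class.

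Suppose that the order is $k\ge2$, and write
$$\mathcal R(z)\mathrm{Len}=\frac{\Phi_0}{(z-h)^k}+\frac{\Phi_1}{(z-h)^{k-1}}+\cdots,\qquad\Phi_0\ne0 .$$
This function is nonnegative for real $z>h$. So $\Phi_0\ge0$, and $\Phi_1\ge0$ on $Z_0=\{\Phi_0=0\}$. By (5.2),
$$\mathcal T_t\Phi_0=e^{ht}\Phi_0,\qquad\mathcal T_t\Phi_1=e^{ht}(\Phi_1+t\Phi_0).\tag{5.6}$$

Apply Lemma 5.2 to $(\mathcal K,\Phi_0)$, and take an ergodic component $\mu_1$ of positive entropy. For $\mu_1$-almost every $x$, the curve $W^u(x)$ does not belong to $Z_0$. Let $O_1$ be the orbit given by Theorem 2.3(3). By (★), the strong unstable curves of $O_1$ do not belong to $Z_0$.

Let $\mathcal C_1$ be the invariant class of standard arcs contained in $\overline{W^{cu}(O_1)}$, and let $\mathcal C_2=\mathcal C_1\cap Z_0$. Choose $\sigma_0\in\mathcal C_1$ with $\Phi_0(\sigma_0)>0$, and run the chain of §5.1 for $(\mathcal C_1,\Phi_0)$. If $\Phi_1$ vanished on $\mathcal C_2$, we would have $|\Phi_1|\le\|\Phi_1\|D^a$ on $\mathcal C_1$. Then (5.6) and Lemma 5.1 would give
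$$|\Phi_1(\sigma_0)+jm\,\Phi_0(\sigma_0)|=e^{-hmj}|\Phi_1(g^j\sigma_0)|\le C\int V(\sigma_j)\,d\nu\le C$$
for all $j$, which is false. So $\Phi_1$ does not vanish identically on $\mathcal C_2$.

By (5.6), Lemma 5.2 applies to $(\mathcal C_2,\Phi_1)$. We obtain an ergodic measure $\mu_2$ of positive entropy such that, almost surely, a neighbourhood of $x$ in $W^u(x)$ belongs to $\mathcal C_2$. By recurrence and backward contraction, the whole curve $W^u(x)$ belongs to $\mathcal C_2$.

Let $O_2$ be the orbit given by Theorem 2.3(3) for $\mu_2$. By (★), its strong unstable curves belong to $\mathcal C_2$. In particular, $W^{cu}(O_2)\subset\overline{W^{cu}(O_1)}$. By Proposition 5.4, one of these curves meets $W^{cs}(O_1)$ transversally. By (★), the strong unstable curves of $O_1$ then belong to $Z_0$, a contradiction. ∎

### 5.4. The other points of the line

*Proof of Proposition 2.6.* Let $\Phi_0\ge0$ be the residue of $\mathcal R(z)\mathrm{Len}$ at $h$. By (5.1) and Lemma 5.5, every pole of $\mathcal R(z)\Phi$ on $\Re z=h$ is simple. By (5.1) and (5.2), the residue $\Psi$ at $h+ib$ satisfies
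$$|\Psi|\le C\Phi_0,\qquad\mathcal T_t\Psi=e^{(h+ib)t}\Psi .$$
Suppose that $b\ne0$ and $\Psi\ne0$. Choose a smooth standard arc $\sigma_0$ with $\Psi(\sigma_0)\ne0$, and apply §5.1 to $(\mathcal K,\Phi_0)$. The resulting measure $\mu$ has maximal entropy.

On each arc $\tau$, the functional $\Psi$ defines a complex measure $m^\Psi_\tau$, with bounded density with respect to $m_\tau$. Let $F$ be this density on $\sigma_0$. When $\Phi_0(\tau)>0$, put
$$\zeta(\tau)=\frac{\Psi(\tau)}{\Phi_0(\tau)},\qquad
\Delta(\tau)=\frac{\|m^\Psi_\tau-\zeta(\tau)m_\tau\|}{\Phi_0(\tau)},$$
where the norm is total variation. On $\{\Phi_0>0\}$, the function $\zeta$ is continuous and $\Delta$ is lower semicontinuous.

Let $F_j$ be the conditional expectation of $F$ with respect to the partition into the arcs $g^{-j}\sigma_j$. Their diameters tend to zero almost surely, by Lemma 5.1. Hence $F_j\to F$ in $L^1(\nu)$. Moreover,
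$$\int\Delta(\sigma_j)\,d\nu=\|F-F_j\|_1,\qquad\int|\zeta(\sigma_j)|\,d\nu=\|F_j\|_1 .$$
It follows that $\Delta=0$ $\Pi$-almost everywhere, and that $\int|\zeta|\,d\Pi=\|F\|_1>0$.

Take an invariant Borel set of full $\mu$-measure on which Theorem 2.3(1) holds. Suppose that a point $x$ of this set is interior to a contracting arc $\tau$, with $\Delta(\tau)=0$ and $x\in\operatorname{supp}m_\tau$. Then put $f(x)=\zeta(\tau)$. Put $f=0$ at all other points.

Two such arcs lie in $W^u(x)$, so they share a subarc around $x$ of positive $\Phi_0$-mass. Hence $f$ is well defined. It is measurable, because its graph over the set where such an arc exists is analytic. The eigenvalue equations give
$$f\circ\phi_t=e^{ibt}f,$$
and (5.4) gives $\int|f|\,d\mu=\|F\|_1>0$.

Thus some ergodic measure of maximal entropy has an eigenfunction with frequency $b\ne0$. This contradicts Theorem 2.3(4). ∎

## 6. Counting geodesic arcs

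We use two classical facts. Let $A\ge0$ be nondecreasing, and suppose that its Laplace transform $\hat A$ converges for $\Re z>h$.

- (Wiener–Ikehara.) If $\hat A(z)-c/(z-h)$ extends continuously to $\Re z\ge h$, then $e^{-hT}A(T)\to c$.
- (Landau.) If $\hat A$ is holomorphic at $h$, then its abscissa of convergence is less than $h$. So $A(T)=O(e^{h'T})$ for some $h'<h$.

*Proof of Theorem 1.3.* The Laplace transform of $\mathrm{length}(\phi_t\Gamma)$ is $\mathcal R(z)\Phi(\Gamma)$, where $\Phi$ is the length functional of the given metric. For large $K$, the function $e^{Kt}\,\mathrm{length}(\phi_t\Gamma)$ is nondecreasing. By Propositions 2.5 and 2.6, the two facts above apply to it, with $h+K$ in place of $h$. ∎

### 6.1. The counting functional

Now let $Y=SM$ with its Liouville form, and let $\mathrm{pr}:SM\to M$ be the projection. The Reeb flow is the geodesic flow. The fibres $S_pM$ are smooth Legendrian circles, and their tangents form a line field in $\xi$. So all previous results apply.

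Let $\chi$ be a smooth probability density supported in $(0,1)$. For an arc $\sigma$, define
$$\mathcal N(\sigma)(q)=\sum_{\substack{x\in\sigma,\ s\in\mathbb R\\ \mathrm{pr}\,\phi_sx=q}}\chi(s).$$
By the area formula, $\mathcal N$ is an additive functional with values in $L^1(M)$, and $\|\mathcal N(\sigma)\|_1\le C|\sigma|$.

**Lemma 6.1.** *For standard arcs, $\|\mathcal N(\sigma)-\mathcal N(\sigma')\|_1\le C\varrho(\sigma,\sigma')^{1/3}$.*

*Proof.* The left side is at most $C\ell$, and $\min\{\sqrt d,\ell\}\le(d\ell)^{1/3}$. So it suffices to bound it by $C\sqrt d$ for small $d$. After lifting to the orientation cover, we may assume that $M$ is oriented.

With $c,c'$ from Lemma 3.2, define maps on $[0,1]^2$ by
$$E(u,s)=\mathrm{pr}\,\phi_sc(u),\qquad E'(u,s)=\mathrm{pr}\,\phi_sc'(u).$$
Their Jacobians $J,J'$ are uniformly Lipschitz, and $|J-J'|\le C\sqrt d$. Let $S$ be the $2$-current on the square with density
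$$\chi(s)\max\{-1,\min\{1,J/\sqrt d\}\}.$$
Its boundary has mass at most $C/\sqrt d$. The currents $E_*S$ and $E'_*S$ have top dimension, so they are functions on $M$. By the area formula, they are within $C\sqrt d$ of $\mathcal N(\sigma)$ and $\mathcal N(\sigma')$ in $L^1$.

Let $H$ be the geodesic homotopy from $E$ to $E'$, which has speed at most $Cd$. Three-dimensional currents in $M$ vanish. The homotopy formula therefore reduces to
$$E'_*S-E_*S=H_*([0,1]\times\partial S),$$
and the right side has mass at most $C\sqrt d$. ∎

### 6.2. Proof of the asymptotic formula

*Proof of Theorem 1.1 and Corollary 1.2.* By Lemma 6.1, the map
$$w\longmapsto\Phi_w=\int w(q)\,\mathcal N(\cdot)(q)\,dq$$
is bounded from $L^\infty(M)$ to $\mathcal B$, and $|\Phi_w|\le C\|w\|_\infty\mathrm{Len}$. Put $\tilde\chi(z)=\int e^{zs}\chi(s)\,ds$. For $\Re z>h$,
$$\mathcal R(z)\Phi_w(S_pM)=\int w(q)\big(\tilde\chi(z)P(z;p,q)+U(z;p,q)\big)\,dq .\tag{6.1}$$
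Here $U$ accounts for geodesic arcs shorter than one, and it is entire as a function with values in $L^1(dq)$. By shrinking the support of $\chi$, we can make $\tilde\chi$ nonzero on any given compact set.

**The Poincaré series.** By Proposition 2.5, $P(z;p,\cdot)$ extends meromorphically to $\Re z>h-\delta$, with values in the dual of $L^\infty(M)$. For $\Re z>h$ it lies in the closed subspace $L^1(M)$, so it does everywhere. By Proposition 2.6, its only possible pole in $\Re z\ge h$ is a simple pole at $h$. Denote the residue by $h\,c(p,\cdot)$.

A Laurent series that converges absolutely in $L^1$ converges at almost every $q$. Cover the half-plane by countably many discs, and compare the sums at a countable dense set of points. This proves assertion (2) for almost every $q$, with residue $h\,c(p,q)$.

**The limit.** The Laplace transform of $T\mapsto n_T(p,q)$ is $P(z;p,q)/z$. So the Wiener–Ikehara theorem gives assertion (1). Applied after integration in $q$, it also gives convergence of the integrals. Scheffé's lemma then gives convergence in $L^1(dq)$.

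**Regularity of $c$.** Locally in $p$, the fibres $S_pM$ can be subdivided into smoothly varying standard arcs. So $p\mapsto\Phi(S_pM)$ is Hölder continuous for each $\Phi\in\mathcal B$. The residue of $\mathcal R$ has finite rank, and hence
$$c(p,q)=\sum_{i=1}^nu_i(p)v_i(q),$$
with linearly independent Hölder functions $u_i$ and with $v_i\in L^1(M)$.

Since $n_T$ is symmetric, so is $c$, almost everywhere. Integrate the identity $c(p,q)=c(q,p)$ in $p$ against bounded functions dual to the $u_i$. This shows that each $v_i$ agrees almost everywhere with a linear combination of the $u_j$. Thus $c$ has a symmetric, nonnegative, Hölder continuous version.

**Nonvanishing of $c$.** The linear form $\Phi\mapsto\int\Phi(S_pM)\,dp$ is bounded on $\mathcal B$. So we may integrate (6.1) in $p$, with $w=1$. The Wiener–Ikehara theorem gives
$$e^{-hT}\iint n_T(p,q)\,dp\,dq\longrightarrow\iint c(p,q)\,dp\,dq .$$
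If $c$ were identically zero, Landau's theorem would give $\iint n_T=O(e^{h'T})$ with $h'<h$. This contradicts Mañé's formula (1.1).

Theorem 1.1 follows. Corollary 1.2 holds with $C=\iint c$ and the open set $\{c>0\}$. ∎
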